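\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}{\mathsf{A}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[1]{\langle #1\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\sgn}{sgn}

\title{Near-Optimal Sketching for All Symmetric Problems,\\
with an Application to Residual Error Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

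\begin{document}
\maketitle

\begin{abstract}
We consider problems on a frequency vector $x\in\Z^n$ whose valid answers are unchanged when coordinates are permuted or negated. We prove that a single linear sketch, subsampling followed by \textsc{CountSketch}, is near-optimal for all of them. If a two-party protocol with any number of rounds solves such a problem with $m$ bits, then this sketch with $m\cdot\poly(\eps^{-1}\log n)$ rows yields an answer that is valid for a vector whose coordinates agree with those of $x$ up to a factor $1\pm\eps$ and rounding. Hence, for problems that tolerate such a perturbation, interaction, adaptivity and non-linearity save at most a $\poly(\eps^{-1}\log n)$ factor. We also give a formula for the complexity. Results of this kind were known for symmetric norms and for sums of a function of one coordinate. We assume no convexity, additivity or monotonicity.

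As an application, we determine up to polylogarithmic factors the space needed to estimate the $k$-residual $\norm{x-x_k}$ in every symmetric norm. It is $k$, plus the cost of estimating the norm, plus the cost of $\sqrt{k}$-sparse recovery. For $\ell_p$ with $p>2$ this is $\widetilde\Theta(k+k^{1/p}n^{1-2/p})$. This settles a question of Li, Lin and Woodruff (ICLR 2024), whose bounds were $\Omega(n^{1-2/p})$ and $\widetilde O(k^{2/p}n^{1-2/p})$.
\end{abstract}

\section{Introduction}

Many basic tasks on a data stream ask for a property of the frequency vector $x$ that depends only on the multiset $\{|x_1|,\dots,|x_n|\}$. Examples are the frequency moments~\cite{AMS99}, the number of distinct elements, the entropy, the sum of the $k$ largest frequencies, and the error of the best $k$-sparse approximation. We call such problems \emph{symmetric}. A large share of the algorithms for them use the sketch of Indyk and Woodruff~\cite{IW05}, which samples the coordinates at rates $1,1/2,1/4,\dots$ and looks for heavy hitters in each sample.

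One would like to know whether this sketch is always the right one; see the universal sketching problem in~\cite{sub}. This has been established for two families. The first consists of sums $\sum_i g(|x_i|)$, for broad classes of functions $g$~\cite{BO10,BOR15,BCWY16}. The second consists of the symmetric norms, for which B{\l}asiok et al.~\cite{BBCKY17} show that the sketch is optimal up to a $\poly(\eps^{-1}\log n)$ factor. Their theorem is the closest predecessor of ours. The proofs for these families rely on additivity or on the triangle inequality, and statistics that have neither property, such as trimmed moments~\cite{LNW26}, have been analyzed one at a time.

The general reductions from turnstile algorithms to linear sketches~\cite{LNW14,AHLW16,KP20,JLY26} do not answer the question. They extract a sketch from a given algorithm, so they say neither what the sketch is nor how large it must be, and an algorithm with several passes gives an adaptive sequence of sketches~\cite{AHLW16}. In communication complexity, permutation-invariant functions of bit strings have been characterized up to polynomial factors~\cite{GKS16}, which is too coarse to determine exponents.

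Residual error estimation is a concrete case that the known theory misses. Let $x_k$ be the best $k$-sparse approximation of $x$. The value $\norm{x-x_k}_p$ tells us whether sparse recovery is worth running, so it matters whether it is cheaper to compute than the approximation itself. For $p>2$, Li, Lin and Woodruff~\cite{LLW24} showed that recovery takes $\widetilde\Theta(k^{2/p}n^{1-2/p})$ space. They left the cost of estimation open between this bound and $\Omega(n^{1-2/p})$. A better upper bound is known under the promise that $\norm{x_k}_p$ and $\norm{x-x_k}_p$ are comparable~\cite{LNW26}.

\subsection{Our Contributions}

We show that subsampling with \textsc{CountSketch} is near-optimal for \emph{every} symmetric problem (Theorem~\ref{thm:main}). Suppose that Alice and Bob, holding $a$ and $b$, can solve the problem on $x=a-b$ with $m$ bits of interactive communication. Then a sketch with $m\cdot\poly(\eps^{-1}\log n)$ rows, which does not depend on the problem, solves it with backward error $\eps$: the answer is valid for a vector obtained by changing each $x_i$ by at most $\lceil\eps|x_i|\rceil$. (Here the entries are polynomially bounded.) In particular, a turnstile algorithm with $P$ passes and $s$ bits can be replaced by one pass of this sketch with $Ps\cdot\poly(\eps^{-1}\log n)$ bits. The complexity is given by an explicit formula that involves only two inputs at a time (Corollary~\ref{cor:formula}). For monotone homogeneous statistics the backward error costs only a factor $1+O(\eps)$, and one vector decoded from the sketch serves all of them at once (Corollary~\ref{cor:plugin}).

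Neither the backward error nor a polynomial dependence on $1/\eps$ can be avoided. Indeed, $(1\pm\eps)$-approximating $\norm{x}_p$ for $p>2$ takes $\widetilde O(\eps^{-4/p}n^{1-2/p})$ bits in two passes but $\Omega(\eps^{-2}n^{1-2/p})$ bits in one~\cite{WZ21}. We have not optimized the exponents in our overhead, and our proof uses invariance under sign changes as well as under permutations.

For residual error estimation we obtain a square-root law (Theorems~\ref{thm:residual} and~\ref{thm:recovery}). For every symmetric norm and $k\le n/2$, up to polylogarithmic factors,
\[
\text{cost of the $k$-residual}\;=\;k\;+\;\text{cost of $\sqrt{k}$-sparse recovery}\;+\;\text{cost of the norm}.
\]
For $\ell_p$ with $p>2$ this is $\widetilde\Theta(k+k^{1/p}n^{1-2/p})$, so neither of the bounds in~\cite{LLW24} is tight. The lower bound holds for interactive protocols and for adaptive real measurements.

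Both results come from one quantity $\kappa(h,g)$, defined for two histograms of magnitudes. The sketch learns the histogram of $x$ up to an error that is small in the sense of $\kappa$, and no protocol of comparable cost can notice such an error. This plan is modeled on Valiant's canonical tester for symmetric properties of distributions~\cite{Val11}. The main work is the lower bound, which has three steps. The first shows that one coordinate is hidden by the others. It uses the information complexity method of~\cite{BJKS04}, in the geometric spirit of~\cite{AJP10}. The second shows that changing $\sqrt r$ out of $r$ random coordinates is no more visible than changing one. This is a Gap-Hamming phenomenon~\cite{CR12}, and compositions of this type appear in~\cite{WZ12}. Our inequality for it is a variance form of the tensorization used in~\cite{HLPS19}; conditional variances also underlie the gap-majority lemma of Sawettamalya and Yu~\cite{SY26}. The third step passes from random counts to exact counts by smoothing at all scales. Exact counts are a known obstacle even for Gap-Hamming~\cite{RY22}, and we must handle them because the problem need not be monotone.

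\section{Preliminaries}

\noindent\textbf{Notation.} Throughout, $n,M\ge2$ are integers, $0<\eps\le1/2$, and the input is $x\in\{-M,\dots,M\}^n$. We write $x_S$ for $x$ with the coordinates outside $S$ set to zero, $x_k$ for the restriction of $x$ to $k$ coordinates of largest magnitude, and $x_{-k}=x-x_k$. The coordinatewise maximum and minimum are $\vee$ and $\wedge$, and $e_\ell$ is a standard basis vector. Logarithms are in base $2$. The notation $A\lesssim B$ hides an absolute constant, and $K$ is a sufficiently large absolute constant. An $\alpha$-approximation of $z\ge0$ is a number in $[z/\alpha,\alpha z]$.

\medskip\noindent\textbf{Symmetric Problems.} A \emph{problem} $\cP$ assigns to each $x\in\Z^n$ a set $\cP(x)$ of valid answers. This includes approximation and promise problems. It is \emph{symmetric} if $\cP(x)$ is invariant under signed permutations of $x$. A vector $x'\in\Z^n$ is an \emph{$\eps$-perturbation} of $x$ if
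\[
\sgn(x_i')=\sgn(x_i)\quad\text{and}\quad|x_i'-x_i|\le\lceil\eps|x_i|\rceil\qquad\text{for all }i.
\]
Zero coordinates stay zero. The rounding matters only for entries below $1/\eps$. If we first multiply $x$ by $\lceil1/\eps\rceil$, then every $\eps$-perturbation has relative error at most $2\eps$ in each coordinate.

\medskip\noindent\textbf{Communication.} Let $Q=200nM$. Alice and Bob hold $a,b\in\{0,\dots,Q-1\}^n$, share random coins, and may use any number of rounds. Let $\CC_M(\cP)$ be the least worst-case number of bits with which Bob can output a member of $\cP(a-b)$ with probability at least $3/4$ whenever $\norm{a-b}_\infty\le2M$. A turnstile algorithm with $P$ passes and $s$ bits gives a protocol with $2Ps$ bits: run it on the stream that inserts $a$ and then deletes $b$.

\medskip\noindent\textbf{Levels and Histograms.} Let $\gamma=\eps/5$. Put $t_0=0$, $I_0=\{0\}$, $t_1=1$, and for $\ell\ge1$
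\[
I_\ell=\{t_\ell,\dots,t_\ell+\lceil\gamma t_\ell\rceil\},\qquad t_{\ell+1}=1+\max I_\ell.
\]
For $\ell\ge1$ we then have
\begin{equation}\label{eq:levels}
|I_\ell|\ge\max\{2,\gamma t_\ell\},\qquad\max I_\ell\le2t_\ell,\qquad(1+\gamma)t_\ell\le t_{\ell+1}\le3t_\ell.
\end{equation}
Let $L=O(\eps^{-1}\log M)$ be the least index with $t_L>M$. The \emph{levels} are $0,\dots,L-1$, and a coordinate has level $\ell$ if its magnitude is in $I_\ell$. A \emph{histogram} is a vector $h=(h_0,\dots,h_{L-1})$ of non-negative integers with sum $n$. The histogram $h(x)$ counts the coordinates of $x$ at each level. Conversely, $v(h)$ is the non-increasing vector with $h_\ell$ entries equal to $t_\ell$.

Let $\mu_h$ be the following distribution on $(a,b)$. Draw $x$ uniformly among the integer vectors with histogram $h$, draw $b\in\Z_Q^n$ uniformly, and set $a=b+x\bmod Q$. Since $\norm{x}_\infty\le2M$, we have $a-b=x$ over the integers with probability at least $0.99$.

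\begin{definition}
The \emph{load} at level $\ell$ is $W_\ell(h)=\sum_{c\ge1}h_c\min\{1,t_c^2/t_\ell^2\}$ for $\ell\ge1$, and $W_0(h)=n$. For $u,v\ge0$ let $\rho(u,v)=\one[u\ne v]+(\sqrt u-\sqrt v)^2$. The \emph{distinguishing cost} of two histograms is
\[
\kappa(h,g)=\min_{\ell:\,h_\ell\ne g_\ell}\frac{W_\ell(h\vee g)}{\rho(h_\ell,g_\ell)},\qquad\kappa(h,h)=\infty.
\]
\end{definition}

Informally, $W_\ell$ buckets are needed to see all coordinates of level $\ell$, and seeing a $1/\rho(h_\ell,g_\ell)$ fraction of them is enough to tell the two counts apart. Note that $W_\ell(h\vee g)\le2n$ and that $W_\ell$ is non-increasing in $\ell\ge1$. The triangle inequality in Euclidean space gives
\begin{equation}\label{eq:rho}
\rho(u,w)\le2\rho(u,v)+2\rho(v,w),\qquad\rho\Big(\sum_iu_i,\sum_iv_i\Big)\le\sum_i\rho(u_i,v_i).
\end{equation}
We also use the bounds $(u-v)^2/(4\max\{u,v\})\le(\sqrt u-\sqrt v)^2\le(u-v)^2/\max\{u,v\}$.

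\begin{lemma}\label{lem:common}
If $\kappa(h,g)\ge8L$, then $W_\ell(h\vee g)\le4W_\ell(h\wedge g)$ for all $\ell$, and $(h\wedge g)_s\ge n/(4L)$ for some level $s$.
\end{lemma}
\begin{proof}
For every level $c$,
\[
(h\vee g)_c\le2(h\wedge g)_c+2\rho(h_c,g_c)\le2(h\wedge g)_c+W_c(h\vee g)/(4L).
\]
Taking $c=s$ with $h_s\ge n/L$ gives the second claim. The first is trivial for $\ell=0$. For $\ell\ge1$, multiply by $\min\{1,t_c^2/t_\ell^2\}$ and sum over $c\ge1$. Since $W_c\min\{1,t_c^2/t_\ell^2\}\le W_\ell$ term by term, we get $W_\ell(h\vee g)\le2W_\ell(h\wedge g)+W_\ell(h\vee g)/4$.
\end{proof}

\noindent\textbf{Count-Sketch.} One repetition of \textsc{CountSketch}~\cite{CCF04} hashes the coordinates pairwise independently into $B$ buckets, multiplies them by $4$-wise independent signs, and stores the sum in each bucket. It estimates $x_i$ by the sign of $i$ times the content of its bucket. Let $w(x,t)=\sum_i\min\{1,x_i^2/t^2\}$ for $t>0$, and let $w(x,0)$ be the number of non-zero entries of $x$.

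\begin{lemma}\label{lem:cs}
The error $\zeta$ of one repetition on a fixed coordinate satisfies {\rm(a)} $\Pr[|\zeta|>\beta t]\le(1+\beta^{-2})w(x,t)/B$ for all $t\ge0$ and $\beta>0$, and {\rm(b)} $\Pr[\zeta\ge0]\ge1/12$ and $\Pr[\zeta\le0]\ge1/12$.
\end{lemma}
\begin{proof}
Another coordinate of magnitude greater than $t$ falls in the bucket with probability at most $w(x,t)/B$. The remaining coordinates contribute an error with second moment at most $t^2w(x,t)/B$. This gives (a). For (b), fix the bucket assignment and assume $\E\zeta^2>0$. We have $\E\zeta=0$ and $\E\zeta^4\le3(\E\zeta^2)^2$, so $(\E|\zeta|)^2\ge\E\zeta^2/3$ by H\"older's inequality. The positive and negative parts of $\zeta$ both have mean $\E|\zeta|/2$, and (b) follows from the Cauchy--Schwarz inequality.
\end{proof}

We end with two standard facts on the Hellinger distance $d_H(P,P')=\norm{\sqrt P-\sqrt{P'}}_2$. Mutual information is measured in nats.

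\begin{lemma}\label{lem:info}
Let $Z$ be a uniform sign, and let $\omega$ have law $P_\pm$ given $Z=\pm1$. Then
\[
\tfrac12d_H(P_+,P_-)^2\le\E\big[\E[Z\mid\omega]^2\big]\le\min\{d_H(P_+,P_-)^2,\;2I(Z;\omega)\}.
\]
\end{lemma}
\begin{proof}
The middle term equals $\frac12\sum_\omega(P_+-P_-)^2/(P_++P_-)$, and $(\sqrt{P_+}+\sqrt{P_-})^2/(P_++P_-)\in[1,2]$. The bound by $2I(Z;\omega)$ is Pinsker's inequality.
\end{proof}

\begin{lemma}[Pythagorean property~\cite{BJKS04}]\label{lem:pyth}
Suppose that the distributions $P_{u,v}$ factor as $P_{u,v}(\omega)=A_u(\omega)B_v(\omega)$ with $A_u,B_v\ge0$. Then $d_H(P_{u,v},P_{u',v})^2+d_H(P_{u,v'},P_{u',v'})^2\le2\,d_H(P_{u,v'},P_{u',v})^2$.
\end{lemma}
\begin{proof}
Use $d_H(P,P')^2=2-2\sum_\omega\sqrt{PP'}$ and $B_v+B_{v'}\ge2\sqrt{B_vB_{v'}}$.
\end{proof}

\section{Sketching Symmetric Problems}

In this section we prove our main result.

\begin{theorem}\label{thm:main}
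For every $m\ge1$ there is a random matrix $S$ with entries in $\{0,\pm1\}$ and
\[
O(m\,\eps^{-4}L^{10}\log^6n)=m\cdot\poly(\eps^{-1}\log(nM))
\]
rows that has the following property. For every symmetric problem $\cP$ with $\CC_M(\cP)\le m$ there is a randomized decoder $\mathcal A$ such that, for every $x\in\{-M,\dots,M\}^n$, with probability at least $0.7$,
\[
\mathcal A(S,Sx)\in\cP(x')\quad\text{for some $\eps$-perturbation $x'$ of $x$.}
\]
The matrix $S$ has $O(\log^2n)$ non-zero entries per column and is described by $\poly\log(nmM/\eps)$ bits.
\end{theorem}

The decoder computes a histogram in polynomial time and then simulates the given protocol. As usual in such reductions, the resources for this final simulation are not counted. They are not needed in Corollary~\ref{cor:plugin} or in Section~\ref{sec:residual}.

\paragraph{Lower Bound.} We first show that two histograms cannot be distinguished with much less than $\kappa$ bits.

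\begin{theorem}\label{thm:lower}
For any histograms $h,g$, any modulus $Q$ and any protocol with $C$ bits of communication, the total variation distance between Bob's outputs under $\mu_h$ and under $\mu_g$ is
\[
O\Big(\eps^{-1}L^2\log^2n\cdot\sqrt{(C+1)/\kappa(h,g)}\Big).
\]
\end{theorem}

We start with a single coordinate hidden among coordinates of some level $c\ge1$. A \emph{noise coordinate} of level $c$ is generated as follows. Its \emph{label} consists of a uniformly chosen player, a uniform $\theta\in\Z_Q$, and two uniform elements $\xi_{+1},\xi_{-1}$ of $\pm I_c=I_c\cup(-I_c)$, all independent. It also has a hidden uniform sign $Z$. The chosen player gets $\theta+\xi_Z$ and the other gets $\theta$. This pair of inputs is distributed as a coordinate of level $c$ under $\mu_h$. Given the label, only one of the two inputs is random.

Fix a deterministic $C$-bit protocol on $N+1$ coordinates, with transcript $\Pi$. For integers $u,v$, choose a position $i$ and $\theta\in\Z_Q$ uniformly, set $(a_i,b_i)=(\theta+u,\theta+v)$, and fill the other positions with independent noise coordinates of level $c$, with labels $D_{-i}$. Let $P_{u,v}$ be the law of $(i,\theta,D_{-i},\Pi)$.

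\begin{lemma}\label{lem:hide}
If $|u-v|\le T$ and $|u'-v|\le T$, then
\[
d_H(P_{u,v},P_{u',v})^2\lesssim\frac{C}{\gamma^2(N+1)}\max\{1,T^2/t_c^2\}.
\]
The same holds with the roles of the players exchanged.
\end{lemma}
\begin{proof}
Write $d(u,v;u',v')=d_H(P_{u,v},P_{u',v'})$. This is a pseudometric on $\Z^2$. It is unchanged if the same integer is added to all four arguments, since this only relabels $\theta$. Given $(i,\theta,D_{-i})$ the two inputs are independent, so the rectangle property of protocols gives the factorization in Lemma~\ref{lem:pyth}. Below, $\xi,\xi',\xi''$ are independent and uniform in $\pm I_c$.

Run the protocol on $N+1$ noise coordinates, with labels $D$. The hidden signs are independent given $D$, so $\sum_iI(Z_i;\Pi\mid D)\le C$. Apply Lemma~\ref{lem:info} for each $i$ and each value of $D$, and average. This gives
\begin{equation}\label{eq:noise}
\E\,d(\xi,0;\xi',0)^2+\E\,d(0,\xi;0,\xi')^2\le\delta^2,\qquad\text{where }\delta^2=\frac{8C}{N+1}.
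\end{equation}

Let $\psi(z)=\E\,d(\xi,0;\xi+z,z)$. By translation invariance, $\psi$ is even and subadditive. Consider the path
\[
(\xi,0)\to(\xi',0)\to(\xi',\xi'-\xi'')\to(\xi+\xi'-\xi'',\xi'-\xi'').
\]
After translation its steps are $(\xi,0)\to(\xi',0)$, $(0,-\xi')\to(0,-\xi'')$ and $(\xi'',0)\to(\xi,0)$. Each has expected length at most $\delta$ by~\eqref{eq:noise}, so $\E\,\psi(\xi'-\xi'')\le3\delta$.

Let $\nu=|I_c|\ge2$. The difference $\xi'-\xi''$ takes each integer value in $[-\nu/2,\nu/2]$ with probability at least $1/(4\nu)$. Therefore $\sum_{|z|\le\nu/2}\psi(z)\le12\nu\delta$. For $0\le z\le\nu/2$, averaging $\psi(z)\le\psi(y)+\psi(z-y)$ over $y=0,\dots,\lfloor\nu/2\rfloor$ gives $\psi(z)\le48\delta$. Since $\lfloor\nu/2\rfloor\ge\nu/3\ge\gamma t_c/3$, subadditivity gives
\begin{equation}\label{eq:psi}
\psi(z)\le48\delta\Big(1+\frac{3|z|}{\gamma t_c}\Big)\qquad\text{for all }z\in\Z.
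\end{equation}

By translation we may assume $v=0$. Apply Lemma~\ref{lem:pyth}, and then the triangle inequality through the point $(\xi+u-\xi',u-\xi')$:
\[
\E\,d(u,0;\xi,0)\le\sqrt2\,\E\,d(u,u-\xi';\xi,0)\le\sqrt2\big(\delta+\E\,\psi(u-\xi')\big)\lesssim\frac{\delta}{\gamma}\max\{1,T/t_c\}.
\]
The last step uses~\eqref{eq:psi} and $|u-\xi'|\le T+2t_c$. The same bound holds for $u'$, and the triangle inequality through $(\xi,0)$ finishes the proof. The construction is symmetric in the two players.
\end{proof}

The next lemma lets us handle many hidden coordinates together.

\begin{lemma}\label{lem:signs}
Let $U,V$ be independent and uniform in $\{\pm1\}^r$, and suppose that they are also independent given a random variable $F$. Let $\alpha_j=\E[U_j\mid F,U_{<j}]$ and $\beta_j=\E[V_j\mid F,V_{>j}]$. Then
\[
\E\big[\E[\inner{U,V}\mid F]^2\big]\le\sum_{j=1}^r\E[\alpha_j^2+\beta_j^2].
\]
\end{lemma}
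\begin{proof}
Let $Y=\sum_j(U_j-\alpha_j)(V_j-\beta_j)$ and $\sigma=\sum_j\E[(1-\alpha_j^2)(1-\beta_j^2)]$. Given $F$, the expectation of a function of $U$ times a function of $V$ factors. The variables $U_j-\alpha_j$ are martingale differences, so $\E[Y\mid F]=0$ and $\E Y^2=\sigma$. Moreover, $\E[U_i(U_j-\alpha_j)\mid F]=0$ for $i<j$, and $\E[V_i(V_j-\beta_j)\mid F]=0$ for $i>j$. Thus only the diagonal terms contribute to $\E[Y\inner{U,V}]$, which also equals $\sigma$. Since $\E\inner{U,V}^2=r$,
\[
\E\big[\E[\inner{U,V}\mid F]^2\big]\le\E\big[(\inner{U,V}-Y)^2\big]=r-\sigma\le\sum_j\E[\alpha_j^2+\beta_j^2].\qedhere
\]
\end{proof}

Now fix a deterministic $C$-bit protocol on $n$ coordinates whose transcript determines whether it accepts, and let $p(h)$ be its acceptance probability under $\mu_h$. We bound the effect of moving $\Delta$ coordinates from one level to another.

\begin{lemma}\label{lem:move}
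Let $h$ and $h'=h+\Delta(e_\ell-e_s)$ be histograms, where $\ell\ne s$ and $\Delta\ge1$. Suppose that $c\ge1$ and $\min\{h_c,h_c'\}\ge N\ge1$, and put $\eta=\frac{C}{\gamma^2N}\max\{1,t_\ell^2/t_c^2,t_s^2/t_c^2\}$. Then
\[
|p(h)-p(h')|\lesssim\sqrt\eta\,\Big(\log n+\frac{\Delta}{\sqrt{1+\min\{h_\ell,h_s'\}}}\Big).
\]
\end{lemma}
\begin{proof}
Let $r_0=\lfloor\min\{h_\ell,h'_s\}/2\rfloor$ and $\varphi(j)=p(h+j(e_\ell-e_s))$ for $-r_0\le j\le\Delta+r_0$. Define the commuting operators $\av\varphi(j)=(\varphi(j)+\varphi(j+1))/2$ and $\nabla\varphi(j)=\varphi(j+1)-\varphi(j)$. We first claim that
\begin{equation}\label{eq:derivative}
|\av^{r-1}\nabla\varphi(j)|\lesssim\sqrt{\eta/r}\qquad\text{whenever }r\ge1\text{ and }[j,j+r]\subseteq[-r_0,\Delta+r_0].
\end{equation}

Let $f=h+je_\ell-(j+r)e_s$. Its entries sum to $n-r$, and $f\ge(h\wedge h')/2$, so $f_c\ge N/2$. Assign roles to the $n$ positions uniformly at random: $r$ of them are numbered \emph{gadgets}, and the others are background coordinates with level counts $f$. Those of level $c$ are noise coordinates. The other background coordinates are drawn as in $\mu_h$, and their label is the pair of inputs itself. Gadget $i$ has a uniform label $(\theta,y,z)\in\Z_Q\times I_\ell\times I_s$ and two uniform signs $U_i,V_i$. In this position,
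\[
\text{Alice gets }\begin{cases}\theta+y,&U_i=1,\\ \theta-z,&U_i=-1,\end{cases}
\qquad\qquad
\text{Bob gets }\begin{cases}\theta,&V_i=1,\\ \theta+y-z,&V_i=-1.\end{cases}
\]
The difference is $U_iy$ if $U_iV_i=1$ and $U_iz$ otherwise. Hence, given all the products $U_iV_i$, of which $X$ equal $1$, the input has law exactly $\mu_{h+(j+X)(e_\ell-e_s)}$. Averaging over the other $r-1$ products for each $i$, we get
\begin{equation}\label{eq:score}
\E\big[\one[\text{accept}]\,\inner{U,V}\big]=\frac r2\,\av^{r-1}\nabla\varphi(j).
\end{equation}

Let $F$ consist of the roles, all labels, and the transcript. Given the roles and labels, Alice's input depends on $U$ and her hidden signs, and Bob's on $V$ and his hidden signs. By the rectangle property, $U$ and $V$ are independent given $F$, so Lemma~\ref{lem:signs} applies.

By Jensen's inequality, $\E\alpha_i^2\le\E[\E[U_i\mid F,U_{-i},V]^2]$. Let $\Gamma$ be the set of $f_c+1$ positions occupied by gadget $i$ and the noise coordinates. Fix $\Gamma$, all roles, labels and signs outside $\Gamma$, and the values $y,z,V_i$ of gadget $i$. This leaves a $C$-bit protocol on $\Gamma$, in which the gadget has a uniform position. The rest of $(F,U_{-i},V)$ is that position, the gadget's $\theta$, the noise labels and the transcript. Its law is $P_{y,v}$ if $U_i=1$ and $P_{-z,v}$ if $U_i=-1$, where $v\in\{0,y-z\}$ is fixed. Lemmas~\ref{lem:info} and~\ref{lem:hide}, with $T=2\max\{t_\ell,t_s\}$, give $\E\alpha_i^2\lesssim\eta$. Likewise $\E\beta_i^2\lesssim\eta$. Acceptance is determined by $F$, so by Lemma~\ref{lem:signs} and the Cauchy--Schwarz inequality the left side of~\eqref{eq:score} is $O(\sqrt{r\eta})$ in absolute value. This proves~\eqref{eq:derivative}.

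It remains to remove the averaging. Let $\varphi_r(j)=\av^{2r}\varphi(j-r)$, so that $\varphi_0=\varphi$. Then
\[
\varphi_{r+1}(j)-\varphi_r(j)=\tfrac14\,(\av^r\nabla)(\av^r\nabla\varphi)(j-r-1).
\]
The coefficients of the operator $\av^r\nabla$ have absolute sum $2\max_i\binom ri2^{-r}\lesssim(r+1)^{-1/2}$. For $j\in\{0,\Delta\}$ and $r<r_0$, all values of $\varphi$ involved lie in the allowed range, and~\eqref{eq:derivative} gives $|\varphi_{r+1}(j)-\varphi_r(j)|\lesssim\sqrt\eta/(r+1)$. Summing over $r$ gives $|\varphi_{r_0}(j)-\varphi(j)|\lesssim\sqrt\eta\log n$ for $j\in\{0,\Delta\}$. Finally, by~\eqref{eq:derivative} again,
\[
|\varphi_{r_0}(\Delta)-\varphi_{r_0}(0)|\le\sum_{j=0}^{\Delta-1}|\av^{2r_0}\nabla\varphi(j-r_0)|\lesssim\Delta\sqrt{\frac{\eta}{2r_0+1}},
\]
and $2r_0+1\ge(1+\min\{h_\ell,h_s'\})/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix a set of outputs and let Bob announce whether his output belongs to it. We write $C$ for the new cost $C+1$. By averaging we may fix the coins, so it is enough to bound $|p(h)-p(g)|$. Let $\kappa=\kappa(h,g)$ and $W_\ell=W_\ell(h\vee g)$. The claim is trivial if $\kappa<8L$, so assume $\kappa\ge8L$ and take $s$ from Lemma~\ref{lem:common}.

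We change the counts at the levels $\ell\ne s$ from $h_\ell$ to $g_\ell$ one at a time, compensating at level $s$. We treat the levels with $g_\ell<h_\ell$ first. The count at $s$ then rises before it falls, so every intermediate histogram is at least $h\wedge g$.

Consider a level $\ell\ne s$ with $h_\ell\ne g_\ell$. If $s>\ell$, let $c=s$, so that $(h\wedge g)_c\ge n/(4L)\ge W_\ell/(8L)$. If $s<\ell$, Lemma~\ref{lem:common} gives a level $c\ge1$ with $(h\wedge g)_c\min\{1,t_c^2/t_\ell^2\}\ge W_\ell/(4L)$. In both cases Lemma~\ref{lem:move} applies with $N=(h\wedge g)_c$ and $\eta\le8LC/(\gamma^2W_\ell)$.

Split the interval between $h_\ell$ and $g_\ell$ into $O(\log n)$ pieces $[u,u']$ with $u'+1\le2(u+1)$. The count at $s$ is always at least $u/(4L)$, and $(u'-u)/\sqrt{1+u}\le3(\sqrt{u'}-\sqrt u)$. So one piece changes $p$ by $O(\sqrt\eta\,(\log n+\sqrt L(\sqrt{u'}-\sqrt u)))$. The total change for level $\ell$ is therefore
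\[
O\Big(\log^2n\,\sqrt{L\,\eta\,\rho(h_\ell,g_\ell)}\Big)=O\Big(\gamma^{-1}L\log^2n\,\sqrt{C/\kappa}\Big).
\]
Summing over the levels proves the theorem.
\end{proof}

\paragraph{Upper Bound.} We next show that a sketch can learn the histogram to the matching accuracy. Call a histogram \emph{admissible} for $x$ if every vector with that histogram is a signed permutation of an $\eps$-perturbation of $x$. For example, $h(x)$ is admissible.

Algorithm~\ref{alg} uses the sketch of~\cite{IW05}. The usual analysis gives relative error on the levels that contribute to the statistic. We need more: exact counts at levels of small load, and only sampling error at all other levels. For this reason each coordinate is classified once, at the first stage at which the repetitions agree on its value.

\begin{algorithm}[t]
\caption{Histogram estimation with parameter $m$}\label{alg}
Set $m_1=38L^4m$, $m_2=KLm_1$, $q=20\lceil K\log n\rceil$ and $J=\lceil\log n\rceil$. Let $B$ be the least power of two with $B\ge K\gamma^{-2}Lm_2$\;
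Set $S_0=[n]$ and $S_{j+1}=\{i\in S_j:\sigma_j(i)=1\}$, with a fresh pairwise independent sign function $\sigma_j$ for each $j$\;
For each stage $j=0,\dots,J$, maintain $q$ independent repetitions of \textsc{CountSketch} with $B$ buckets on $x_{S_j}$\;
After the stream, set $\tilde g\gets0$\;
\ForEach{$i\in[n]$}{
  \For{$j=0,\dots,J$, while $i\in S_j$ and $i$ is not yet recorded}{
    Let $\lambda^-$ and $\lambda^+$ be the $(q/20)$-th smallest and the $(q/20)$-th largest of the $q$ estimates of $x_i$ at stage $j$, and let $y=\min\{|\lambda^-|,|\lambda^+|\}$\;
    \If{$\lambda^+-\lambda^-\le\gamma y$}{
      Record $i$ with value $y$ and weight $2^j$: add $2^j$ to $\tilde g_\ell$, where $y\in I_\ell$\;
    }
  }
}
\KwRet{the vector $g$ obtained from $\tilde g$ by changing a largest entry so that the sum is $n$}\;
\end{algorithm}

If a recorded value lies beyond the last level, or if $g$ has a negative entry, the algorithm returns an arbitrary histogram. Fix $x$, let $h=h(x)$, and let $G_c$ be the total weight of the recorded coordinates whose true level is $c$.

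\begin{lemma}\label{lem:counts}
With probability at least $0.97$, every recorded value satisfies $y\le|x_i|\le(1+\gamma)y$, and $\rho(G_c,h_c)\le201LW_c(h)/m_2$ for every level $c$.
\end{lemma}
\begin{proof}
Write $W_c=W_c(h)\le n$, and let $j_c\le J$ be the least $j\ge0$ with $2^{-j}W_c\le m_2$. By~\eqref{eq:levels}, $w(x,t_c)\le4W_c$. By Markov's inequality, with probability at least $0.99$ we have $w(x_{S_{j_c}},t_c)\le400Lm_2$ for all $c$.

Given such samples, Lemma~\ref{lem:cs} and Chernoff bounds show that the following hold with probability at least $0.99$. First, $\lambda^-\le x_i\le\lambda^+$ for all $j$ and $i\in S_j$, because $1/12>1/20$. This gives the claim on recorded values. Second, if $i\in S_{j_c}$ has level $c$, then at stage $j_c$ both $\lambda^\pm$ are within $\gamma t_c/4$ of $x_i$, because one repetition fails to be this accurate with probability at most $1/100$. Such a coordinate passes the test, so it is recorded at stage $j_c$ or earlier.

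Let $Y_j$ be the weight of the level-$c$ coordinates recorded before stage $j$, plus $2^j$ times the number of the other level-$c$ coordinates in $S_j$. Then $Y_0=h_c$, and $Y_{j_c}=G_c$ on the events above. We bound $Y_{j_c}$ without conditioning on these events. Let $A_j$ be the set of level-$c$ coordinates in $S_j$ that are not recorded by the end of stage $j$. Then
\[
Y_{j+1}-Y_j=2^j\sum_{i\in A_j}\sigma_j(i),
\]
and $\sigma_j$ is independent of stages $0,\dots,j$. Hence $Y_j$ is a martingale whose $j$-th increment has second moment $4^j\,\E|A_j|\le2^jh_c$. If $j_c=0$ or $h_c=0$, then $Y_{j_c}=h_c$. Otherwise $W_c>m_2$ and $\mathrm{Var}(Y_{j_c})\le2h_cW_c/m_2$. By Chebyshev's inequality, with probability at least $0.99$ all such levels satisfy
\[
\rho(Y_{j_c},h_c)\le1+(Y_{j_c}-h_c)^2/h_c\le201LW_c/m_2.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:upper}
Algorithm~\ref{alg} with $m\ge1$ uses a linear sketch with $O(m\,\eps^{-2}L^6\log^2n)$ rows. With probability at least $0.97$, its output $g$ satisfies $\kappa(g,h')\ge m$ for some histogram $h'$ that is admissible for $x$.
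\end{theorem}
\begin{proof}
The sketch has $(J+1)qB$ rows. Assume the event of Lemma~\ref{lem:counts}. Let $G_{c,\ell}$ be the part of $G_c$ that was added to $\tilde g_\ell$. By~\eqref{eq:levels}, it vanishes unless $\ell\in\{c-1,c\}$. If $G_{c,c-1}>0$, then some recorded integer $y$ satisfies $y<t_c\le(1+\gamma)y$. In that case $c\ge2$ and $\gamma t_c>1$, so any elements of $I_{c-1}$ and $I_c$ differ by at most $2\gamma t_c+3\le\eps t_c$.

We construct $h'$ by moving coordinates down in the same proportions. If $G_c>0$, round the two numbers $G_{c,\ell}h_c/G_c$ up or down to integers $H_{c,\ell}$ with sum $h_c$. If $G_c=0$, let $H_{c,c}=h_c$. All other $H_{c,\ell}$ are zero. By the previous paragraph, $h'_\ell=\sum_cH_{c,\ell}$ defines an admissible histogram, and $W_\ell(h)\le9W_\ell(h')$ by~\eqref{eq:levels}.

If $G_c=h_c$, then $H_{c,\ell}=G_{c,\ell}$. In general $|\sqrt{H_{c,\ell}}-\sqrt{G_{c,\ell}}|\le1+|\sqrt{h_c}-\sqrt{G_c}|$. So $\rho(G_{c,\ell},H_{c,\ell})\le3\rho(G_c,h_c)$ in all cases. Summing over $c\in\{\ell,\ell+1\}$ with~\eqref{eq:rho}, we get
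\begin{equation}\label{eq:tilde}
\rho(\tilde g_\ell,h'_\ell)\le6\cdot201\,LW_\ell(h)/m_2\le W_\ell(h')/m_1\qquad\text{for all }\ell.
\end{equation}

It remains to check the entry $s$ that is changed in the last line. If $\tilde g=h'$, then $g=h'$. Otherwise~\eqref{eq:tilde} implies $n\ge m_1$. It also implies $|\tilde g_\ell-h'_\ell|\le3n/\sqrt{m_1}\le n/(2L^2)$ for all $\ell$. Since $\tilde g_s$ is a largest entry, $h'_s\ge n/L-n/L^2\ge n/(2L)$. Since $g$ and $h'$ have the same sum, $|g_s-h'_s|\le3Ln/\sqrt{m_1}\le n/(2L)$. Thus $g_s\ge0$, and using $W_s(h')\ge h_s'$,
\[
\rho(g_s,h'_s)\le1+\frac{18L^3n}{m_1}\le\frac{19L^3n}{m_1}\le\frac{38L^4W_s(h')}{m_1}=\frac{W_s(h')}{m}.
\]
Together with~\eqref{eq:tilde}, this gives $\kappa(g,h')\ge m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run Algorithm~\ref{alg} with parameter $m^*=Km\,\eps^{-2}L^4\log^4n$. The decoder draws $(a,b)\sim\mu_g$, simulates the protocol for $\cP$ on $(a,b)$, and returns Bob's output.

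With probability at least $0.97$ there is an admissible $h'$ with $\kappa(g,h')\ge m^*$. Fix such $g$ and $h'$. Let $\mathcal V$ be the union of the sets $\cP(x')$ over all $\eps$-perturbations $x'$ of $x$. Since $\cP$ is symmetric and $h'$ is admissible, under $\mu_{h'}$ the output lies in $\mathcal V$ with probability at least $0.74$. By Theorem~\ref{thm:lower}, this probability changes by at most $0.01$ under $\mu_g$. The decoder therefore succeeds with probability at least $0.73-0.03=0.7$.
\end{proof}

\paragraph{Consequences.} The two bounds give a formula for the complexity of a decision problem. Let $\mathcal Y,\mathcal N\subseteq\{-M,\dots,M\}^n$ be non-empty and closed under signed permutations. Let $\mathcal Y^+$ and $\mathcal N^+$ consist of the $\eps$-perturbations of their members whose entries lie in the levels $0,\dots,L-1$. For two sets of vectors, define $\kappa(\mathcal Y,\mathcal N)=\max_{x\in\mathcal Y,\,y\in\mathcal N}\kappa(h(x),h(y))$.

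\begin{corollary}\label{cor:formula}
Any $C$-bit protocol that distinguishes $\mathcal Y^+$ from $\mathcal N^+$ has $C+1\ge\kappa(\mathcal Y,\mathcal N)/\poly(\eps^{-1}\log(nM))$. If $\kappa(\mathcal Y^+,\mathcal N^+)$ is finite, a linear sketch with $(1+\kappa(\mathcal Y^+,\mathcal N^+))\poly(\eps^{-1}\log(nM))$ rows distinguishes $\mathcal Y$ from $\mathcal N$.
\end{corollary}
\begin{proof}
For $x\in\mathcal Y$ and $y\in\mathcal N$, the protocol's outputs under $\mu_{h(x)}$ and $\mu_{h(y)}$ are at distance at least $0.48$, so Theorem~\ref{thm:lower} gives the first claim. For the second, run Algorithm~\ref{alg} with $m=8L+16\kappa(\mathcal Y^+,\mathcal N^+)$, and accept if $\kappa(g,h(x'))\ge m$ for some $x'\in\mathcal Y^+$. If $\kappa(g,h')\ge m$ and $\kappa(g,h'')\ge m$, then~\eqref{eq:rho} and Lemma~\ref{lem:common} give $\rho(h'_\ell,h''_\ell)\le8(W_\ell(h')+W_\ell(h''))/m$, so $\kappa(h',h'')\ge m/16$. This cannot happen with $h'$ coming from $\mathcal Y^+$ and $h''$ from $\mathcal N^+$. Correctness follows from Theorem~\ref{thm:upper}.
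\end{proof}

Call $f:\R^n\to[0,\infty)$ a \emph{monotone statistic} if it is invariant under signed permutations, is non-decreasing in each $|x_i|$, and satisfies $f(\lambda x)=\lambda f(x)$ for $\lambda>0$. Symmetric norms, their residuals and their trimmed versions are examples. Let $\eps\le1/4$ and $\Lambda=\lceil1/\eps\rceil$. Theorem~\ref{thm:main}, applied to $\Lambda x$, turns a protocol that $\alpha$-approximates $f$ into a sketch that $\alpha(1+O(\eps))$-approximates it. At the price of squaring $\alpha$, we need not know the protocol at all.

\begin{corollary}\label{cor:plugin}
From a linear sketch of $x$ with $m\cdot\poly(\eps^{-1}\log(nM))$ rows, one can compute in polynomial time a vector $\hat x$ such that the following holds with probability at least $0.97$. Simultaneously for all $\alpha\ge1$ and all monotone statistics $f$ whose $\alpha$-approximation has $\CC_{\Lambda M}\le m$, the value $f(\hat x)$ is an $\alpha^2(1+O(\eps))$-approximation of $f(x)$.
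\end{corollary}
\begin{proof}
Apply the sketch of Theorem~\ref{thm:main} to $\Lambda x$ and let $\hat x=v(g)/\Lambda$. Assume the event of Lemma~\ref{lem:counts}, which does not depend on $f$. Under $\mu_g$, the protocol's output is valid for a vector with histogram $g$ with probability at least $0.74$, and for an $\eps$-perturbation of $\Lambda x$ with probability at least $0.73$. So some output is valid for both, and the values of $f$ on these two vectors are within a factor $\alpha^2$. The second value is $(1\pm2\eps)\Lambda f(x)$. Every level $\ell\ge1$ with $g_\ell>0$ contains a recorded value of size at least $\Lambda/2$, so $\max I_\ell\le(1+O(\eps))t_\ell$. Hence the first value is $(1+O(\eps))\Lambda f(\hat x)$.
\end{proof}

\section{Residual Error Estimation}\label{sec:residual}

We now evaluate the distinguishing cost for the residual $\norm{x_{-k}}$, where $\norm{\cdot}$ is any norm on $\R^n$ that is invariant under signed permutations. In this section $n$ is sufficiently large, $n\le M\le\poly(n)$ and $0\le k\le n/2$. We use the standard fact that such a norm is monotone under weak majorization~\cite[Chapter~IV]{Bha97}: if $u,u'$ are non-negative and non-increasing and every prefix sum of $u$ is at most that of $u'$, then $\norm u\le\norm{u'}$.

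Let $\one^j$ be the vector whose first $j$ entries are $1$ and whose other entries are $0$. Define
\[
\phi(j)=\norm{\one^j},\qquad R(j)=\max\{\norm z_2^2:\norm z_\infty\le1,\ \norm z\le\phi(j)\},
\]
\[
E(k)=k+R(\lceil\sqrt k\rceil)+\max_{1\le j\le n}\frac{R(j)}{j}.
\]
The function $R$ is non-decreasing, and $j\le R(j)\le n$. By majorization, $\phi(j)/j$ is non-increasing. Scaling $z$ then shows that $R(j)/j^2$ is non-increasing. Considering $j\le\lceil\sqrt k\rceil$ and $j>\lceil\sqrt k\rceil$ separately, we get
\begin{equation}\label{eq:E}
k+R(j)\min\{1,(k+j)/j^2\}\le E(k)\qquad\text{for }1\le j\le n.
\end{equation}
Also, for $t>0$ and $\lambda\ge1$,
\begin{equation}\label{eq:load}
\norm{x_{-k}}\le\lambda t\,\phi(j)\quad\Longrightarrow\quad w(x,t)\le k+\lambda^2R(j),
\end{equation}
because the vector with entries $\min\{1,|(x_{-k})_i|/t\}/\lambda$ is feasible in the definition of $R(j)$.

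Let $\mathrm{res}(h)=\norm{v(h)_{-k}}$. We first show that histograms with a large distinguishing cost have nearly the same residual.

\begin{lemma}\label{lem:stable}
If $\kappa(h,g)>32L^3\eps^{-4}E(k)$, then $(1-\eps)\,\mathrm{res}(g)\le(1+\eps)\,\mathrm{res}(h)$.
\end{lemma}
\begin{proof}
We may assume $\mathrm{res}(g)\ge\mathrm{res}(h)$. For $\ell\ge1$ let $N_\ell=\sum_{c\ge\ell}h_c$ and $j_\ell=\max\{N_\ell-k,0\}$, and define $N_\ell',j_\ell'$ in the same way for $g$. After sorting, $v(h)_{-k}$ equals $\sum_{\ell\ge1}(t_\ell-t_{\ell-1})\one^{j_\ell}$, and similarly for $g$. The terms for $g$ with $j'_\ell\le(1+\eps)j_\ell$ add up to a vector of norm at most $(1+\eps)\,\mathrm{res}(h)$, by majorization. So it is enough to show that $t_\ell\phi(j'_\ell)\le\eps\,\mathrm{res}(g)/L$ whenever $j_\ell'>(1+\eps)j_\ell$.

Suppose this fails at level $\ell$, and write $j=j'_\ell\ge1$. Applying~\eqref{eq:load} to $v(h)$ and $v(g)$ gives $W_\ell(h\vee g)\le2k+2L^2\eps^{-2}R(j)$. We also have $N'_\ell=k+j$ and $N'_\ell-N_\ell\ge\eps j/2$. By~\eqref{eq:rho},
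\[
1+\frac{\eps^2j^2}{16(k+j)}\le\rho(N_\ell,N'_\ell)\le\sum_{c\ge\ell}\rho(h_c,g_c)\le\frac{L\,W_\ell(h\vee g)}{\kappa(h,g)}.
\]
With~\eqref{eq:E}, this gives $\kappa(h,g)\le32L^3\eps^{-4}E(k)$, a contradiction.
\end{proof}

The hard instances consist of spikes at a level $\ell$ and noise at level $1$, where $I_1=\{1,2\}$. For them we use the levels with $\eps=1/2$.

\begin{lemma}\label{lem:instance}
Let $\alpha\ge1$ be a constant. For every $1\le j\le n$ there are an integer $1\le N\le n/4$ and a level $\ell\ge2$ such that $t_\ell\phi(j)>8\alpha^2\phi(N)$ and $N/t_\ell^2=\Omega(R(j)/\log n)$.
\end{lemma}
\begin{proof}
Let $z$ attain $R(j)$, with $1\ge z_1\ge\dots\ge z_n\ge0$. Choose $i$ to maximize $iz_i^2$. Then $iz_i^2=\Omega(R(j)/\log n)$, since the harmonic sum is $O(\log n)$. Let $N=\min\{i,\lfloor n/4\rfloor\}\ge i/8$. We have $z_i\phi(N)\le\norm z\le\phi(j)$. Take the first $\ell$ with $t_\ell>8\alpha^2/z_i$. By~\eqref{eq:levels}, $t_\ell\le24\alpha^2/z_i$. This gives both claims, and $t_\ell=O(\sqrt{n\log n})\le M$.
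\end{proof}

\begin{theorem}\label{thm:residual}
For every symmetric norm, there is a linear sketch with $E(k)\poly(\eps^{-1}\log n)$ rows and bits that gives a $(1\pm\eps)$-approximation of $\norm{x_{-k}}$ with probability at least $0.97$. For every constant $\alpha$, any protocol that $\alpha$-approximates $\norm{x_{-k}}$ uses $E(k)/\poly(\log n)$ bits.
\end{theorem}
\begin{proof}
For the upper bound, run Algorithm~\ref{alg} on $\Lambda x$, where $\Lambda=\lceil1/\eps\rceil$, with $m=33L^3\eps^{-4}E(k)$. Output $\mathrm{res}(g)/\Lambda$. The admissible histogram $h'$ of Theorem~\ref{thm:upper} satisfies $\mathrm{res}(h')=(1\pm2\eps)\Lambda\norm{x_{-k}}$. Apply Lemma~\ref{lem:stable} to $g$ and $h'$ in both orders, and rescale $\eps$.

For the lower bound, fix $1\le j\le n/4$ and take $N,\ell$ from Lemma~\ref{lem:instance}. Let $h$ have $N$ coordinates at level $1$, $k$ at level $\ell$, and the others at level $0$. Let $g=h+j(e_\ell-e_0)$. A vector with histogram $h$ has residual at most $2\phi(N)$, and a vector with histogram $g$ has residual at least $t_\ell\phi(j)>8\alpha^2\phi(N)$. So the protocol distinguishes $\mu_h$ from $\mu_g$ with constant advantage.

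The two histograms differ at levels $\ell$ and $0$. We have $W_\ell(h\vee g)=k+j+N/t_\ell^2\le n=W_0$ and $\rho(h_\ell,g_\ell)\le1+j^2/(k+j)$. Since $h_0\ge n/4$, also $\rho(h_0,g_0)\le1+4j^2/(k+j)$. Therefore
\[
\kappa(h,g)=\Omega\Big(\Big(k+\frac{R(j)}{\log n}\Big)\min\Big\{1,\frac{k+j}{j^2}\Big\}\Big).
\]
For $k\ge1$ and $j=\lceil\sqrt k\rceil$, the minimum is at least $1/4$, which gives the first two terms of $E(k)$. A general $j\le n/4$ gives $R(j)/j$. For $j>n/4$ we have $R(j)/j\le4$, and at least one bit is always needed. The claim now follows from Theorem~\ref{thm:lower}.
\end{proof}

The case $k=0$ shows that the last term of $E(k)$ is the cost of estimating the norm itself, which was determined in different terms in~\cite{BBCKY17}. For $\ell_p$ with $p>2$, H\"older's inequality and the vector $z=(j/n)^{1/p}\one^n$ give $R(j)=j^{2/p}n^{1-2/p}$. This answers the question of~\cite{LLW24}.

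\begin{corollary}
For $p>2$, $1\le k\le n/2$ and constant $\eps$, the turnstile space complexity of $(1\pm\eps)$-approximating $\norm{x-x_k}_p$ is $\widetilde\Theta(k+k^{1/p}n^{1-2/p})$.
\end{corollary}

The lower bound also holds for $d\le n$ adaptive real linear measurements, provided that the algorithm is correct on all of $\R^n$. This follows by rounding, as in~\cite{PW11}. We may assume that the measurement vectors are orthonormal. On the input $x+\zeta$ with $\zeta\sim N(0,n^{-6}I)$, the answer to a query $u$ is then $\inner{u,x}$ plus fresh $N(0,n^{-6})$ noise. The players exchange $\inner{u,a}$ and $\inner{u,b}$ to accuracy $n^{-5}$ and add the noise publicly. This takes $O(d\log n)$ bits and simulates the algorithm to within total variation distance $o(1)$. With probability $1-o(1)$, adding $\zeta$ changes the residual by at most $\norm\zeta\le\norm\zeta_1\phi(1)=o(\phi(1))$, so the protocol still distinguishes $\mu_h$ from $\mu_g$.

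\paragraph{Sparse Recovery.} To complete the square-root law, we show that $R(k)$ is the cost of finding a $k$-sparse $\hat x$ with $\norm{x-\hat x}\le\alpha\norm{x_{-k}}$. For $\ell_p$ with $p>2$ this is the result of~\cite{LLW24}, and the algorithm is the same.

\begin{theorem}\label{thm:recovery}
For every symmetric norm and $1\le k\le n/2$, a linear sketch with $O(\eps^{-2}R(k)\log n)$ rows solves $k$-sparse recovery with $\alpha=1+\eps$ and probability at least $0.99$. For every constant $\alpha$, any protocol for this problem uses $R(k)/\poly(\log n)$ bits.
\end{theorem}
\begin{proof}
Let $t=\eps\norm{x_{-k}}/\phi(k)$. Then $w(x,t)\le2\eps^{-2}R(k)$, by~\eqref{eq:load} if $t>0$ and because $x$ is $k$-sparse if $t=0$. By Lemma~\ref{lem:cs}, the median of $O(\log n)$ repetitions with $O(\eps^{-2}R(k))$ buckets estimates every coordinate to within $t$ with probability at least $0.99$. Let $\hat x$ keep the $k$ estimates of largest magnitude, on a set $T$. Pair each of the top $k$ coordinates of $x$ that is outside $T$ with a coordinate of $T$ that is outside the top $k$. Paired magnitudes differ by at most $2t$, so
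\[
\norm{x-\hat x}\le\norm{x-x_T}+t\phi(k)\le\norm{x_{-k}}+3t\phi(k)=(1+3\eps)\norm{x_{-k}}.
\]
Rescaling $\eps$ gives the upper bound.

Now consider a $C$-bit protocol. If $b=0$ and $a$ is a $0/1$ vector supported on $[k]$, Bob must output $a$, so $C=\Omega(k)$. Take $N,\ell$ from Lemma~\ref{lem:instance} with $j=k$. In dimension $n-k+1$, let $h$ have $N$ coordinates at level $1$ and the others at level $0$, and let $g=h+e_\ell-e_0$. Then $\kappa(h,g)\ge N/(2t_\ell^2)=\Omega(R(k)/\log n)$.

The players distinguish $\mu_h$ from $\mu_g$ as follows. They publicly append $k-1$ random coordinates of level $\ell$, permute all coordinates at random, and run the protocol. If $\hat x$ is $k$-sparse, Bob learns the differences on its support with $O(k\log n)$ more bits. He accepts if he finds an original coordinate of level $\ell$. Under $\mu_h$ this happens with probability at most $0.01$.

Under $\mu_g$ the padded vector has $k$ spikes, and a valid $\hat x$ has error at most $2\alpha\phi(N)<t_\ell\phi(k)/4$. If its support misses $i$ spikes, its error is at least $t_\ell\phi(i)\ge(i/k)t_\ell\phi(k)$. So $i<k/4$. Given the padded input and the run of the protocol, the original spike is uniform among the $k$ spikes. Bob therefore accepts with probability at least $0.74\cdot3/4$. Theorem~\ref{thm:lower} gives $C+k\log n\ge R(k)/\poly(\log n)$, and the claim follows since $C=\Omega(k)$.
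\end{proof}

\end{document}
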